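\documentclass[11pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\Qb}{\mathbf{Q}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Hs}{\mathsf{H}}
\newcommand{\ts}{\mathsf{t}}
\newcommand{\cost}{\mathfrak{c}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm{d}}
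\DeclareMathOperator{\diam}{diam}

\title{Multiplicative chaos and the level sets of planar Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We build multiplicative chaos measures on the points of infinite multiplicity of a planar Brownian motion, for which the tree of excursions around a typical point has a prescribed law. We use them to answer two questions from the list of open problems of M\"orters and Peres. First, some point is visited on a set of times of positive Hausdorff $\phi$-measure if, and only if, $\liminf_{r\to0}\phi(r)\log(1/r)>0$. Second, the set of points with local time $a$, in the sense of Bass, Burdzy and Khoshnevisan, has Hausdorff dimension $2-\kappa a$. The universal constant $\kappa$ is given by a variational formula and satisfies $0.637<\kappa<0.755$. In particular, this dimension is strictly larger than the dimension $2-a$ of Brownian multiplicative chaos, and there are points whose local time exceeds $2$.
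\end{abstract}

\tableofcontents

\section{Introduction and main results}

Planar Brownian motion misses any given point, and yet it returns to some exceptional points infinitely often. Let $B$ be a standard planar Brownian motion started at the origin and let $\tau$ be its exit time from the unit disc $\D$. The \textbf{level set} of $z\in\C$ is
\[
T(z):=\{t\in[0,\tau]:B_t=z\}.
\]
Dvoretzky, Erd\H{o}s and Kakutani \cite{DEK} proved that some level sets are uncountable, and Le Gall \cite{LG} showed that any totally disconnected compact set is realised, up to an increasing homeomorphism. In the opposite direction, Kaufman's theorem \cite{Kau} implies that all level sets have Hausdorff dimension zero.

\medskip
A quantitative theory was initiated by Bass, Burdzy and Khoshnevisan \cite{BBK}. Let $N(z,\eps)$ be the number of excursions from $z$ to $z$, completed before $\tau$, which reach distance $\eps$ from $z$. The set of points with \textbf{local time} $a>0$ is
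\[
A_a:=\Big\{z\in\C:\lim_{\eps\to0}\frac{N(z,\eps)}{\log(1/\eps)}=a\Big\}.
\]
For $a<1/2$, they constructed a natural measure of dimension $2-a$ on $A_a$. The construction was extended to all $a<2$ by A\"id\'ekon, Hu and Shi \cite{AHS} and by Jego \cite{Jeg}, and the measure is known as \textbf{Brownian multiplicative chaos}. A\"id\'ekon, Berestycki, Jego and Lupu \cite{ABJL} then built its counterpart for the Brownian loop soup. All these measures are characterised by their \textbf{rooted measure}, that is, by the law of the picture seen from a typical point. In each case, this picture contains a Poisson cloud of excursions from that point.

\medskip
Two basic questions were left open by these works. Both are among the open problems that close the book of M\"orters and Peres \cite{MP}. How large can a level set be, in terms of Hausdorff measure? What is the Hausdorff dimension of $A_a$? We will see that the points which decide these questions are not the typical points of Brownian multiplicative chaos. To find them, we construct chaos measures whose rooted measures are not Poissonian.

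\subsection{Hausdorff measure of the level sets}

A gauge function is a nondecreasing function $\phi:[0,1)\to[0,\infty)$ with $\phi(0^+)=0$. We write $\Hc^\phi$ for the associated Hausdorff measure and we set $\phi_0(r):=1/\log(1/r)$. The first question, which goes back to Taylor \cite{Tay}, asks for which $\phi$ some level set has positive $\Hc^\phi$-measure.

\begin{theorem}\label{th:gauge}
\begin{enumerate}
\item Almost surely, for every gauge function $\phi$,
\[
\exists z\in\C:\ \Hc^\phi(T(z))>0\qquad\Longleftrightarrow\qquad\liminf_{r\to0}\phi(r)\log(1/r)>0.
\]
\item There is a constant $h_*\in(0,1.57)$ such that $\sup_{z}\Hc^{\phi_0}(T(z))=h_*$ a.s. For each $h\in(0,h_*)$,
\[
\dim\{z:\Hc^{\phi_0}(T(z))\ge h\}=2(1-h/h_*)\qquad\text{a.s.}
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The implication from left to right in Point 1 is elementary (Lemma \ref{lem:cover}). The converse requires new points. At a typical point of Brownian multiplicative chaos, the level set is the range of a subordinator with logarithmic Laplace exponent, and its exact gauge is larger than $\phi_0$ by an iterated logarithm \cite{FP}. The level sets that we produce are much more evenly spread.
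\end{remark}

\subsection{Dimension of the set of points with a given local time}

To our knowledge, the best bounds available so far were
\begin{equation}\label{eq:known}
2-a\le\dim A_a\le2-a/e,\qquad a\in(0,2).
\end{equation}
The upper bound is due to \cite{BBK} and the lower bound to \cite{BBK,AHS}. It is natural to expect the lower bound to be sharp. Indeed, when thickness is measured by the occupation of small discs, the dimension of the set of $a$-thick points is $2-a$, by the theorem of Dembo, Peres, Rosen and Zeitouni \cite{DPRZ}; see also \cite[Theorem 1.11]{ABJL}. It turns out that neither bound in \eqref{eq:known} is sharp.

\begin{theorem}\label{th:dim}
Let $\kappa$ be the constant defined in \eqref{eq:kappa} below. For each $a\in(0,2/\kappa)$,
\[
\dim A_a=2-\kappa a\qquad\text{a.s.},
\]
and for each $a>2/\kappa$, the set $A_a$ is a.s.\ empty. Moreover, $\kappa_-\le\kappa\le\kappa_+$, where
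\[
\kappa_-:=\frac4{15}(4-\log5)=0.637\ldots,\qquad\kappa_+:=\sqrt5-1-\log\frac{1+\sqrt5}{2}=0.754\ldots
\]
\end{theorem}

In particular, $A_a$ is nonempty for every $a\le2.64$, although thick points in the sense of \cite{DPRZ} do not exist beyond $a=2$.

\begin{remark}
We have no closed form for $\kappa$ or $h_*$. We also do not decide whether $A_{2/\kappa}$ is empty, or whether the supremum $h_*$ is attained.
\end{remark}

\subsection{Chaos with a prescribed rooted measure}\label{sec:introtrees}

Both theorems come from a general formula for the dimension of the set of points around which the excursions form a tree of a given type. Let $\T$ be the set of rooted, ordered, locally finite trees. A \textbf{word} $w$ of length $|w|=n$ records generations $0,\dots,n$ of a tree. We write $\ts|_n$ for the word of length $n$ of $\ts\in\T$, and we equip $\T$ with the topology generated by the cylinders $[w]:=\{\ts:\ts|_{|w|}=w\}$. Let $\Pb$ be the law of the Galton--Watson tree in which a vertex of generation $j$ has $i\ge0$ children with probability $p_j^i(1-p_j)$, where
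\[
p_0:=\frac12,\qquad p_j:=\frac{2j-1}{4j},\quad j\ge1.
\]

\begin{definition}
Let $s\ge0$. A probability measure $\Qb$ on $\T$ is \textbf{$s$-tame} if there is $C<\infty$ such that $\Qb[w]\le Ce^{s|w|^2}\Pb[w]$ for every word $w$. The \textbf{cost} of a Borel set $E\subset\T$ is
\[
\cost(E):=\inf\{s\ge0:\text{some $s$-tame law $\Qb$ satisfies }\Qb(E)=1\}\in[0,\infty].
\]
\end{definition}

Let $k_j(\ts)$ be the number of vertices of generation $j$ which have infinitely many descendants. The constant in Theorem \ref{th:dim} is
\begin{equation}\label{eq:kappa}
\kappa:=\cost\big(\{\ts:k_j(\ts)/j^2\to1\}\big).
\end{equation}

Fix $b>0$. The excursions of $B$ between circles of radii approximately $e^{-bj^2}$ around $z$ form a tree $\Tc(z)$, whose infinite rays are the visits to $z$. We will show that $\{z:\Tc(z)\in E\}$ has dimension at most $2-\cost(E)/b$, and that this bound cannot be improved, for every Borel set $E$.

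The idea behind the lower bound is taken from \cite{ABJL}. There, the martingale which approximates the chaos is identified as the Radon--Nikodym derivative of the rooted law with respect to the original law, both restricted to a coarse $\sigma$-algebra \cite[Section 8.1]{ABJL}; see also \cite{Sha} in the Gaussian setting. We use this identity as a definition. We \emph{choose} a law $\Qb$ for the tree seen from the root, and we integrate over $z$ its density on the first $n$ generations of $\Tc(z)$. When $\Qb$ is tame enough, this converges to a measure whose rooted measure is given by $\Qb$. Densities of this kind were used by Evans \cite{Eva} and by Pemantle and Peres \cite{PP} to study polar sets of tree-indexed processes. The decoupling of excursions that we need follows \cite{DPRZ}, and the Galton--Watson structure of crossing numbers appears for instance in \cite{BK}.

\medskip
Let us explain informally why $\kappa<1$. Points whose crossing numbers are those of an $xa$-thick point have codimension $xa$, and their local time is typically $xa$. But the crossing numbers do not determine the local time, which also depends on how the crossings are nested. Rearranging them so that the local time becomes $a$ costs at most $(1/x-1+\log x)a$ in codimension. As $x$ decreases from $1$, the saving is linear in $1-x$ whereas this extra cost is quadratic. The best choice of $x$ gives $\kappa_+$.

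\paragraph*{Organisation of the paper}
Section \ref{sec:background} introduces the tree of excursions. In Section \ref{sec:high}, we state the intermediate results and deduce both theorems from them. Section \ref{sec:first} contains the one-point estimates and the upper bounds on dimension, and Section \ref{sec:second} constructs the chaos. Sections \ref{sec:explicit} and \ref{sec:lower} bound the relevant costs from above and from below. A version of Frostman's lemma is proved in the appendix.

\section{Background}\label{sec:background}

\subsection{The reference tree}

Let $Z_j$ denote the size of generation $j$. By definition,
\begin{equation}\label{eq:Pw}
\Pb[w]=\prod_{j<|w|}p_j^{Z_{j+1}}(1-p_j)^{Z_j}.
\end{equation}
Under $\Pb$, the contour of the tree is a nearest-neighbour walk, started at $0$ and stopped at $-1$, which steps from $j$ to $j+1$ with probability $p_j$. The function equal to $j^2$ at $j\ge0$ and to $-1$ at $-1$ is harmonic for this walk. Hence, from $n-1$, the walk hits $-1$ before $n$ with probability $(2n-1)/(n^2+1)$. Since $Z_n$ counts the steps from $n-1$ to $n$,
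\begin{equation}\label{eq:tail}
\Pb(Z_n>m)\le\exp\Big(-m\,\frac{2n-1}{n^2+1}\Big),\qquad m\in\mathbb N.
\end{equation}
If $\Qb$ is $s$-tame and the event $U_n$ depends only on $\ts|_n$, then by Borel--Cantelli,
\begin{equation}\label{eq:BC}
\limsup_{n\to\infty}n^{-2}\log\Pb(U_n)<-s\qquad\Longrightarrow\qquad\Qb(U_n\text{ infinitely often})=0.
\end{equation}
For $M\ge1$, we introduce the compact set
\[
\T_M:=\{\ts\in\T:Z_j\le M(j+1)^4\text{ for all }j\ge0\}.
\]
By \eqref{eq:tail} and \eqref{eq:BC}, an $s$-tame law gives positive mass to some $\T_M$. Conditioned on this set, it is still $s$-tame. In the definition of $\cost(E)$, we may therefore restrict ourselves to laws carried by some $\T_M$.

We will also need a Hausdorff measure on the rays of a tree. Writing $|v|$ for the generation of a vertex $v$, let
\[
\Hs(\ts):=\lim_{n\to\infty}\ \inf_{\Pi}\sum_{v\in\Pi}|v|^{-2},
\]
where $\Pi$ runs over the sets of vertices of generation at least $n$ which meet every infinite ray from the root. By K\H{o}nig's lemma, such a set contains an ancestor of every vertex of some generation. The infimum is therefore upper semicontinuous in $\ts$, and $\Hs$ is Borel. The functions $k_j$ are Borel as well. Taking for $\Pi$ the $k_j$ vertices of generation $j$ which lie on infinite rays, we get
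\begin{equation}\label{eq:Hk}
\Hs(\ts)\le\liminf_{j\to\infty}k_j(\ts)/j^2.
\end{equation}

\subsection{The tree of excursions around a point}

Fix $b>0$ and $r_0>0$. For $j\ge0$, set
\[
\eta_j:=(j+2)^{-6},\qquad r_{j+1}:=r_j\min\big(e^{-b(2j+1)},\ \eta_j/100\big),
\]
and let $\ell_j$ be the largest integer power of $2$ not exceeding $\eta_jr_j$. For large $j$, the radius $r_j$ is a constant multiple of $e^{-bj^2}$. A \textbf{cell} of level $j$ is a half-open dyadic square of side $\ell_j$. Let $D_j(z)$ be the open disc of radius $r_j$ with the same centre as the cell of level $j$ containing $z$. Then
\begin{equation}\label{eq:discs}
D(z,(1-\eta_j)r_j)\subset D_j(z)\subset D(z,(1+\eta_j)r_j)\qquad\text{and}\qquad\overline{D_{j+1}(z)}\subset D_j(z).
\end{equation}
We fix a cell $\Box$ of level $0$ whose disc $D_0$ satisfies $\overline{D_0}\subset\D\setminus\{0\}$. Letting $r_0$ run over the positive rationals, countably many such cells cover $\D\setminus\{0\}$. Constants may depend on $b$, $r_0$ and $\Box$, and on $M$ and $\Qb$ when these are present.

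\begin{definition}
For $z\in\Box$, the tree $\Tc(z)$ has root $[0,\tau]$. For $j\ge1$, its vertices of generation $j$ are the connected components of $\{t<\tau:B_t\in D_{j-1}(z)\}$ during which $B$ visits $\overline{D_j(z)}$. Ancestry is given by inclusion, and siblings are ordered chronologically.
\end{definition}

Each generation is finite by continuity of $B$. The word $\Tc(z)|_n$ depends on $z$ only through its cell of level $n$. The next lemma translates our two problems in terms of $\Tc(z)$.

\begin{lemma}\label{lem:dict}
Almost surely, for all $z\in\Box$ and $a>0$,
\[
z\in A_a\iff\frac{k_j(\Tc(z))}{j^2}\to ab,\qquad\text{and}\qquad\Hc^{\phi_0}(T(z))=\frac1{2b}\Hs(\Tc(z)).
\]
\end{lemma}

\begin{proof}
Almost surely, for each $\eps>0$, every short enough interval $I\subset[0,\tau]$ satisfies
\begin{equation}\label{eq:modulus}
|I|^{1/2+\eps}\le\diam B(I)\le|I|^{1/2-\eps}.
\end{equation}
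The upper bound is H\"older continuity. The lower bound follows from a union bound over dyadic intervals, since $\P(\diam B[0,\delta]\le u\sqrt\delta)\le Ce^{-c/u^2}$.

Each time in $T(z)$ defines an infinite ray. Conversely, the intervals along an infinite ray intersect in a nonempty compact interval on which $B$ equals $z$. By \eqref{eq:modulus}, this is a single time. Thus $k_j$ is the number of vertices of generation $j$ which meet $T(z)$, and exactly $(k_j-1)_+$ excursions from $z$ leave $D_{j-1}(z)$. By \eqref{eq:discs},
\[
N(z,2r_{j-1})\le(k_j-1)_+\le N(z,r_{j-1}/2).
\]
The first claim follows, because $N(z,\cdot)$ is monotone and $\log(1/r_j)\sim bj^2$.

Fix $\eps\in(0,b)$. By \eqref{eq:modulus}, for large $j$, each vertex of generation $j$ has length at most $e^{-(2b-\eps)j^2}$. This gives $\Hc^{\phi_0}(T(z))\le\Hs(\Tc(z))/(2b-\eps)$. Next, between two times of $T(z)$ which lie in distinct vertices of generation $j$, the path leaves $D_{j-1}(z)$. For large $j$, these times are therefore at least $e^{-(2b+\eps)j^2}$ apart. It follows that a subset of $T(z)$ of small diameter $\delta>0$ lies in a single vertex $v$ with $|v|^{-2}\le(2b+2\eps)\phi_0(\delta)$. A singleton lies in vertices of arbitrarily large generation. Hence $\Hs(\Tc(z))\le(2b+2\eps)\Hc^{\phi_0}(T(z))$, and we let $\eps\to0$.
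\end{proof}

\section{High-level description of the proofs}\label{sec:high}

The first two results relate dimension to cost.

\begin{proposition}\label{prop:upper}
Let $E\subset\T$ be Borel. Almost surely, the set $\{z\in\Box:\Tc(z)\in E\}$ is empty if $\cost(E)>2b$, and has dimension at most $2-\cost(E)/b$ otherwise.
\end{proposition}

\begin{proposition}\label{prop:chaos}
There is a deterministic probability measure $\nu$ on $\Box$ with the following property. Let $s<2b$ and let $\Qb$ be an $s$-tame law carried by some $\T_M$. Then there is a random measure $\Mc_\Qb$ on $\Box$, measurable with respect to $(B_t)_{t\le\tau}$, such that for every Borel function $F\ge0$,
\begin{equation}\label{eq:rooted}
\E\int F(z,\Tc(z))\,\Mc_\Qb(\d z)=\iint F(z,\ts)\,\nu(\d z)\,\Qb(\d\ts).
\end{equation}
Moreover, for every $d\in(0,2-s/b)$,
\begin{equation}\label{eq:energy}
\E\iint|z-z'|^{-d}\,\Mc_\Qb(\d z)\,\Mc_\Qb(\d z')<\infty.
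\end{equation}
\end{proposition}

The third result gathers the estimates on costs. It does not involve Brownian motion.

\begin{proposition}\label{prop:costs}
\begin{enumerate}
\item $\cost(\{k_j/j^2\to1\})\le\kappa_+$.
\item There is $c_0>0$ such that $\cost(\{\Hs\ge c_0\})<\infty$.
\item $\cost(\{\liminf k_j/j^2\ge1\})\ge\kappa_-$.
\end{enumerate}
\end{proposition}

Finally, to deal with irregular gauge functions, we need a covering bound which is valid at all scales.

\begin{lemma}\label{lem:cover}
Almost surely, for all small enough $r$, every level set can be covered by at most $7\log(1/r)$ intervals of length $r$.
\end{lemma}

\begin{proof}[Proof of Theorems \ref{th:gauge} and \ref{th:dim}, assuming the results above]
We treat two cases together:
\[
\begin{array}{lll}
A=A_a,&E=\{k_j/j^2\to1\},&b=1/a;\\[2pt]
A=\{z:\Hc^{\phi_0}(T(z))\ge h\},\quad&E=\{\Hs\ge1\},\quad&b=1/(2h).
\end{array}
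\]
In both, Lemma \ref{lem:dict} gives $A\cap\Box=\{z\in\Box:\Tc(z)\in E\}$. We claim that, almost surely,
\begin{equation}\label{eq:claim}
A=\emptyset\ \text{ if }\cost(E)>2b,\qquad\dim A=2-\cost(E)/b\ \text{ if }\cost(E)<2b.
\end{equation}
The origin and the points of $\partial\D$ are visited at most once up to time $\tau$. Emptiness and the upper bound therefore follow from Proposition \ref{prop:upper}, applied to countably many cells.

For the lower bound, let $0<d<2-\cost(E)/b$. Choose $s<(2-d)b$ and an $s$-tame law $\Qb$ carried by $E\cap\T_M$ for some $M$. By Proposition \ref{prop:chaos}, the measure $\Mc_\Qb$ is carried by $A$, has finite $d$-energy, and is nonzero with some probability $q>0$.

To reach probability one, let $\tau_n$ be the exit time from $D(0,1/n)$. Let $\Mc^{(n)}$ be the measure obtained from $(B_t)_{t\le\tau_n}$ by the same construction, after Brownian scaling. The event that $\Mc^{(n)}\ne0$ for infinitely many $n$ has probability at least $q$, hence one by Blumenthal's law. Since points are polar, the strong Markov property and Fubini's theorem show that $\Mc^{(n)}$-almost no point is visited after $\tau_n$. The property defining $A$ is invariant under Brownian scaling, as $\phi_0(cr)\sim\phi_0(r)$ for $c>0$. Thus every $\Mc^{(n)}$ is carried by $A$. Almost surely, $A$ then carries a nonzero measure of finite $d$-energy, so that $\dim A\ge d$. This proves \eqref{eq:claim}.

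Theorem \ref{th:dim} follows from the first case of \eqref{eq:claim} and Points 1 and 3 of Proposition \ref{prop:costs}.

We turn to Theorem \ref{th:gauge}. Apply Proposition \ref{prop:chaos} to a tame law carried by $\{\Hs\ge c_0\}$, with $b$ large. By Lemma \ref{lem:dict}, with positive probability some level set has $\Hc^{\phi_0}$-measure at least $c_0/(2b)$. The emptiness statement in \eqref{eq:claim} then forces $\cost(\{\Hs\ge1\})<\infty$. By \eqref{eq:Hk} and Point 3 of Proposition \ref{prop:costs}, this cost is at least $\kappa_-$. Hence
\[
h_*:=1/\cost(\{\Hs\ge1\})\in(0,1/\kappa_-]\subset(0,1.57),
\]
and Point 2 of the theorem follows from \eqref{eq:claim}.

If $\liminf\phi/\phi_0>0$, then $\Hc^\phi\ge c\Hc^{\phi_0}$ for some $c>0$, and Point 2 provides the required $z$. If $\liminf\phi/\phi_0=0$, Lemma \ref{lem:cover} gives $\Hc^\phi(T(z))\le7\liminf\phi(r)\log(1/r)=0$ for all $z$.
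\end{proof}

\section{First moment computations}\label{sec:first}

\subsection{Law of the tree of excursions}

Fix $z\in\Box$ and $n\ge1$, and write $D_j=D_j(z)$. To each vertex of generation $n$ we associate an \textbf{inner piece} of the path, which runs from its first visit to $\overline{D_n}$ until its exit from $D_{n-1}$. Let $\Gc_n(z)$ be the $\sigma$-algebra generated by the sequence of remaining pieces, each parametrised from time zero. The word $\Tc(z)|_n$ is $\Gc_n(z)$-measurable. By the strong Markov property, given $\Gc_n(z)$, the inner pieces are independent Brownian motions with prescribed starting points, conditioned on their exit points from $D_{n-1}$.

\begin{lemma}\label{lem:law}
There is $n_0$ such that the following holds for each $M\ge1$, uniformly over $z\in\Box$ and over the words $w$ with $[w]\cap\T_M\ne\emptyset$. We have
\begin{equation}\label{eq:law1}
\pi_z(w):=\P(\Tc(z)\in[w])=e^{O(1)}\,\Pb[w],
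\end{equation}
and for $n_0\le n\le|w|$,
\begin{equation}\label{eq:law2}
\P\big(\Tc(z)\in[w]\,\big|\,\Gc_n(z)\big)=e^{O(1/n)}\,\frac{\Pb[w]}{\Pb[w|_n]}\,\mathbf 1_{\{\Tc(z)\in[w|_n]\}}.
\end{equation}
\end{lemma}

\begin{proof}
For $j\ge1$, a step from level $j$ is a portion of the path which starts on $\partial D_j$ and ends upon hitting $\partial D_{j+1}$ (an up-step) or $\partial D_{j-1}$ (a down-step). A step from level $0$ starts at the origin or on $\partial D_0$, and ends on $\partial D_1$ or $\partial\D$. The successive steps form the contour of $\Tc(z)$.

During a step from level $j\ge1$, the process $\log|B-z|$ is a bounded martingale. By \eqref{eq:discs}, it is within $2\eta_i$ of $\log r_i$ on $\partial D_i$. Whatever the starting point, the probability of an up-step is therefore
\[
\frac{\log(r_{j-1}/r_j)+O(\eta_j)}{\log(r_{j-1}/r_{j+1})},
\]
which equals $p_j+O(\eta_j)$ for large $j$. At each of the finitely many other levels, including $0$, it is bounded away from $0$ and $1$. Hence, at every level, up-steps and down-steps have probabilities $p_je^{O(\eta_j)}$ and $(1-p_j)e^{O(\eta_j)}$.

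The event $\{\Tc(z)\in[w]\}$ prescribes the sequence of steps from levels $j<|w|$. It includes $Z_{j+1}$ up-steps and $Z_j$ down-steps from level $j$. Since $[w]$ meets $\T_M$,
\begin{equation}\label{eq:errors}
\sum_{n\le j<|w|}\eta_j(Z_j+Z_{j+1})\le\frac{2M}{n+1},\qquad n\ge0.
\end{equation}
The strong Markov property and \eqref{eq:Pw} now give \eqref{eq:law1}.

For \eqref{eq:law2}, we may assume that $n<|w|$. Densities below are taken with respect to the uniform law on $\partial D_{n-1}$. From any point of $\overline{D_n}$, the exit point of $D_{n-1}$ has density $1+O(\eta_n)$, by the explicit form of the Poisson kernel. Starting on $\partial D_n$, the paths which hit $\partial D_{n+1}$ before exiting contribute $p_n+O(\eta_n)$ to this density, by the strong Markov property. The down-steps therefore contribute $(1-p_n)e^{O(\eta_n)}$ when $n$ is large.

Now consider one inner piece, and prescribe its steps from levels $n\le j<|w|$. The last of them is a down-step from level $n$. The density of the exit point on this event is thus a product of factors $p_je^{O(\eta_j)}$ and $(1-p_j)e^{O(\eta_j)}$, one for each prescribed step. To condition on the exit point, we divide by $1+O(\eta_n)$. Multiplying over the $Z_n$ inner pieces and using \eqref{eq:errors} gives \eqref{eq:law2}.
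\end{proof}

\subsection{Proof of Proposition \ref{prop:upper} (upper bound on the dimension)}

We will use the following dual description of the cost, which is proved in Appendix \ref{app:frostman}.

\begin{lemma}\label{lem:frostman}
Let $E\subset\T$ be Borel, $0\le s<\cost(E)$, $M\ge1$ and $\eps>0$. There is a set $W$ of words whose cylinders cover $E\cap\T_M$ and such that $\sum_{w\in W}e^{s|w|^2}\Pb[w]\le\eps$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
We first check that a.s.\ there is $M$ such that $\Tc(z)\in\T_M$ for all $z\in\Box$. From $\partial D_{j-1}(z)$, the path leaves $D(z,2)\supset\D$ before hitting $\overline{D_j(z)}$ with probability at least
\[
\frac{\log(r_{j-1}/(4r_j))}{\log(1/r_j)}\ge\frac cj.
\]
Hence $\P(Z_j(\Tc(z))>j^4)\le e^{-cj^3}$. There are $e^{O(j^2)}$ cells of level $j$ in $\Box$, so the assertion follows from Borel--Cantelli.

It is therefore enough to consider $E\cap\T_M$ for fixed $M$. We may assume that $\cost(E)>0$. Let $d\in[0,2]$ and $s$ satisfy $(2-d)b<s<\cost(E)$. Take $W$ as in Lemma \ref{lem:frostman}, and discard the words whose cylinders miss $\T_M$. For each $w\in W$, select the cells of level $|w|$ in $\Box$ on which $\Tc(z)\in[w]$. The selected cells cover $\{z\in\Box:\Tc(z)\in E\cap\T_M\}$. By \eqref{eq:law1} and because $\ell_n=e^{-(b+o(1))n^2}$, the sum of the $d$-th powers of their sides has expectation at most
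\[
C\sum_{w\in W}\ell_{|w|}^{\,d-2}\,\Pb[w]\le C'\sum_{w\in W}e^{s|w|^2}\Pb[w]\le C'\eps.
\]
As $\eps$ is arbitrary, the set has a.s.\ zero $d$-dimensional Hausdorff content. If $\cost(E)>2b$, we can take $d=0$. The expected number of selected cells is then at most $C'\eps$, so the set is a.s.\ empty.
\end{proof}

\subsection{Proof of Lemma \ref{lem:cover} (covering the level sets)}

\begin{proof}
Let $y\in\overline\D$ and let $r$ be small. Let $\sigma_1$ be the hitting time of $\overline{D(y,r)}$, and let $\sigma_{i+1}$ be the first visit to this disc at or after time $\sigma_i+r$. Given the path up to $\sigma_i$, the probability that $|B_{\sigma_i+r}-y|\le r^{3/5}$ is at most $r^{1/5}$. From a point at distance at least $r^{3/5}$ from $y$, the probability of hitting $\overline{D(y,r)}$ before leaving $D(y,3)$ is at most $3/5+o(1)$. For small $r$ and $k=\lceil6\log(1/r)\rceil$, we deduce that
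\[
\P(\sigma_{k+1}\le\tau)\le(2/3)^k\le r^{2.4}.
\]
Outside this event, the intervals $[\sigma_i,\sigma_i+r]$, $i\le k$, cover $T(z)$ for all $z\in\overline{D(y,r)}$. We cover $\overline\D$ by $O(r^{-2})$ such discs and apply Borel--Cantelli along $r=2^{-n}$. Other values of $r$ follow by monotonicity, after replacing $6$ by $7$.
\end{proof}

\section{Second moment computations and rooted measure}\label{sec:second}

In this section we prove Proposition \ref{prop:chaos}. We work on a Cantor set of full dimension, on which any two discs $D_j(z)$ and $D_j(z')$ are either equal or disjoint.

\subsection{The approximating measures}

We retain the cell $\Box$ at level $0$. Inside each retained cell of level $j-1$, we retain $m_j:=\lfloor\ell_{j-1}/(5r_j)\rfloor^2$ cells of level $j$. We choose them with closures in the interior of that cell and with centres at least $3r_j$ apart. This is possible, with $m_j\ge100$, because $\ell_{j-1}\ge50r_j$ and $\ell_j\le r_j/64$. Let $\Kc$ be the compact set of points all of whose cells are retained. Let $\nu$ be the probability measure on $\Kc$ which gives the same mass to all retained cells of a given level. Since $\log m_j=2b(2j-1)+O(\log(j+1))$, this mass is
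\begin{equation}\label{eq:mass}
(m_1\cdots m_n)^{-1}=e^{-(2b+o(1))n^2}\qquad\text{at level }n.
\end{equation}

Let $\Qb$ be as in Proposition \ref{prop:chaos}. We define
\[
f_n(z):=\frac{\Qb[\Tc(z)|_n]}{\pi_z(\Tc(z)|_n)},\qquad\Mc_n(\d z):=f_n(z)\,\nu(\d z).
\]
Thus $f_n(z)$ is the density of $\Qb$ with respect to the law of $\Tc(z)$, on the first $n$ generations. Since $\Qb$ is carried by $\T_M$, \eqref{eq:law1} gives
\begin{equation}\label{eq:fbound}
\E f_n(z)=1\qquad\text{and}\qquad f_n(z)\le Ce^{sn^2}.
\end{equation}
Taking expectations in \eqref{eq:law2} shows that $\Pb[w]/\Pb[w|_n]=e^{O(1/n)}\pi_z(w)/\pi_z(w|_n)$. We insert this in \eqref{eq:law2}, multiply by $\Qb[w]/\pi_z(w)$ and sum over the words of length $N$. The result is
\begin{equation}\label{eq:mart}
\E[f_N(z)\mid\Gc_n(z)]=e^{O(1/n)}f_n(z),\qquad n_0\le n\le N.
\end{equation}

\subsection{Two-point estimate and convergence}

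For distinct $z,z'\in\Kc$, let $n(z,z')\ge1$ be the first level at which their cells differ.

\begin{lemma}\label{lem:twopoint}
For distinct $z,z'\in\Kc$, the quantity $\E[f_N(z)f_{N'}(z')]$ converges as $N,N'\to\infty$. It is at most $Ce^{s(n(z,z')+1)^2}$ for all $N,N'$.
\end{lemma}

\begin{proof}
Write $n=n(z,z')$ and $l_0=\max(n+1,n_0)$. We have $D_j(z)=D_j(z')$ for $j<n$, whereas $D_n(z)$ and $D_n(z')$ have disjoint closures. Hence $\overline{D_n(z)}$ meets none of the circles $\partial D_j(z')$, $j\ge0$. For $l\ge l_0$, the inner pieces of generation $l$ at $z$ stay in $\overline{D_n(z)}$, so the whole tree $\Tc(z')$ is $\Gc_l(z)$-measurable. The same holds with $z$ and $z'$ exchanged. By \eqref{eq:mart}, for $N\ge l\ge l_0$ and any $N'$,
\[
\E[f_N(z)f_{N'}(z')]=e^{O(1/l)}\,\E[f_l(z)f_{N'}(z')].
\]
Taking $l=l_0$ and using \eqref{eq:fbound} gives the upper bound when $N\ge l_0$. When $N<l_0$, it follows directly from \eqref{eq:fbound}. A second application of \eqref{eq:mart} gives
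\[
\E[f_N(z)f_{N'}(z')]=e^{O(1/l)}\,\E[f_l(z)f_l(z')],\qquad N,N'\ge l\ge l_0,
\]
so this bounded double sequence is Cauchy.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:chaos}]
By \eqref{eq:mass}, the set $\{n(z,z')=n\}$ has $\nu\otimes\nu$-measure at most $e^{-(2b+o(1))n^2}$, and the diagonal is null. As $s<2b$, the bound in Lemma \ref{lem:twopoint} is integrable. For each retained cell $R$, dominated convergence shows that $\E[\Mc_N(R)\Mc_{N'}(R)]$ converges as $N,N'\to\infty$. Consequently, $\Mc_N(R)$ converges in $L^2$. The limits are a.s.\ finitely additive, and the sets $R\cap\Kc$ are compact and open in $\Kc$. The limits are therefore the masses of a random measure $\Mc_\Qb$ on $\Kc$.

Let $R$ be a retained cell of level $n$ and let $|w|=n$. The event $G=\{\Tc(z)\in[w]\}$ is the same for all $z\in R$. By definition of $f_N$, we have $\E[\mathbf 1_G\Mc_N(R)]=\nu(R)\Qb[w]$ for $N\ge n$. Letting $N\to\infty$ proves \eqref{eq:rooted} for $F=\mathbf 1_{R\times[w]}$, and a monotone class argument gives the general case.

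Finally, $|z-z'|\ge r_{n(z,z')}$. The energy in \eqref{eq:energy} is therefore at most
\[
\sum_{n\ge1}r_n^{-d}\sum_{R\text{ of level }n-1}\Mc_\Qb(R)^2.
\]
This bound also accounts for the diagonal, since it is infinite if there is an atom. By Lemma \ref{lem:twopoint}, the inner sum has expectation at most $\sum_{i\ge n}e^{(s-2b+o(1))i^2}$. Since $r_n^{-d}=e^{(db+o(1))n^2}$ and $db+s<2b$, we obtain \eqref{eq:energy}.
\end{proof}

\section{Two explicit rooted laws}\label{sec:explicit}

We now prove Points 1 and 2 of Proposition \ref{prop:costs}. In both cases, we start from a tree without leaves which has the desired behaviour. We then add many other vertices, so as to make it less unlikely under $\Pb$.

\subsection{Dressing a skeleton}

Call \textbf{skeleton} a random ordered tree $S$ without leaves, whose generation sizes $\alpha_j$ are deterministic and satisfy $\alpha_j\asymp j^2$ and $\alpha_{j+1}-\alpha_j=O(j)$ as $j\to\infty$. Let $\Omega_n$ be such that every value of $S|_n$ has probability at most $1/\Omega_n$.

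Fix $x>0$ and set $\beta_j:=\alpha_j+\lfloor xj^3/2\rfloor$. We build a tree which contains $S$ and has generation sizes $\beta_j$. The vertices of $S$ are called marked. Suppose that generation $j$ has been built, and give the marked vertices their children in $S$. A vertex with $i\ge0$ marked children offers $i+1$ slots, situated before, between and after these children. This makes $\beta_j+\alpha_{j+1}$ slots in total. We distribute $\beta_{j+1}-\alpha_{j+1}$ indistinguishable unmarked children among them. The distribution is chosen, independently of everything else, uniformly among the
\begin{equation}\label{eq:slots}
G_j:=\binom{\beta_j+\beta_{j+1}-1}{\beta_{j+1}-\alpha_{j+1}}
\end{equation}
possibilities. Let $\Qb$ be the law of the resulting tree, with the marks forgotten.

\begin{lemma}\label{lem:dress}
For every word $w$ of length $n\ge2$,
\[
\log\frac{\Qb[w]}{\Pb[w]}\le\alpha_n\log\frac{exn^3}{2\alpha_n}-\log\Omega_n+\sum_{j=1}^{n-1}\Big(\frac{2(xj^2-\alpha_j)^2}{xj^3}+\frac{\alpha_j}{j}\Big)+O(n\log n).
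\]
\end{lemma}

\begin{proof}
We may assume that $w$ has generation sizes $\beta_j$. A marking of $w$ determines $S|_n$ and all the choices made in the construction. Since $S$ has no leaves, a marking is determined by its restriction to generation $n$. Hence, by \eqref{eq:Pw},
\begin{equation}\label{eq:count}
\frac{\Qb[w]}{\Pb[w]}\le\binom{\beta_n}{\alpha_n}\frac1{\Omega_n}\prod_{j<n}\Big(G_j\,p_j^{\beta_{j+1}}(1-p_j)^{\beta_j}\Big)^{-1}.
\end{equation}
The logarithm of the binomial coefficient is at most $\alpha_n\log(e\beta_n/\alpha_n)$, which is the first term in the statement up to $O(n)$.

To estimate the product, put $m=\beta_j+\beta_{j+1}-1$ and $i=\beta_{j+1}-\alpha_{j+1}$. Then
\[
G_j\,p_j^{\beta_{j+1}}(1-p_j)^{\beta_j}=\bigg[\binom mi p_j^i(1-p_j)^{m-i}\bigg]\,(1-p_j)\Big(\frac{p_j}{1-p_j}\Big)^{\alpha_{j+1}}.
\]
As $j\to\infty$, we have $m=xj^3+O(j^2)$ and
\[
\Delta:=i-mp_j=\frac{\beta_{j+1}-\beta_j}2+\frac{\beta_j+\beta_{j+1}}{4j}-\alpha_{j+1}+O(1)=xj^2-\alpha_j+O(j).
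\]
By Stirling's formula, minus the logarithm of the square bracket equals
\[
\frac{\Delta^2}{2mp_j(1-p_j)}+O\Big(\frac{|\Delta|^3}{m^2}+\log m\Big)=\frac{2(xj^2-\alpha_j)^2}{xj^3}+O(\log j).
\]
Moreover, $\alpha_{j+1}\log\frac{1-p_j}{p_j}=\alpha_{j+1}\log\frac{2j+1}{2j-1}=\alpha_j/j+O(1)$. It remains to sum over $j$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:costs}, Point 1 (local time)}

\begin{proof}
Take $\alpha_0=1$ and $\alpha_j=j^2$ for $j\ge1$. Independently for each $j$, let the offspring numbers of generation $j$ in $S$ be uniform among the ways of writing $\alpha_{j+1}$ as an ordered sum of $\alpha_j$ positive integers. We can then take
\[
\Omega_n=\prod_{j=1}^{n-1}\binom{j^2+2j}{2j+1}.
\]
The logarithm of the $j$-th factor is $2j\log(ej/2)+O(\log(j+1))$, so that
\[
\log\Omega_n=n^2\log(en/2)-n^2/2+O(n\log n).
\]
The sum in Lemma \ref{lem:dress} equals $\big((1-x)^2/x+1/2\big)n^2+O(n)$. Therefore
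\[
\log\frac{\Qb[w]}{\Pb[w]}\le\Big(x+\frac1x-1+\log x\Big)n^2+O(n\log n).
\]
For $x=(\sqrt5-1)/2$, the coefficient of $n^2$ is $\kappa_+$. With this choice, $\Qb$ is $s$-tame for every $s>\kappa_+$.

We still have to check that the dressing creates no new infinite ray. An unmarked vertex of generation $j$ offers one slot and has only unmarked children. Given $S$ and the previous generations, its mean number of children is
\[
\frac{\beta_{j+1}-\alpha_{j+1}}{\beta_j+\alpha_{j+1}}=1+\frac{3-4/x}{j}+O(j^{-2}).
\]
Since $x<4/3$, the product of these means, from any generation on, tends to zero. Every unmarked vertex thus has finitely many descendants a.s. Hence $k_j=j^2$ for all $j\ge1$, $\Qb$-a.s.
\end{proof}

\subsection{Proof of Proposition \ref{prop:costs}, Point 2 (Hausdorff measure)}

\begin{proof}
We build $S$ in rounds, in each of which every line of descent splits exactly once. Round $i\ge0$ starts with $2^i$ vertices and lasts $L_i:=2^{\lfloor i/2\rfloor}$ generations. At each of these generations, we choose $d_i:=2^{\lceil i/2\rceil}$ vertices uniformly among those whose line has not yet split in the round. They get two children, and all other vertices get one. Note that $L_id_i=2^i$. If generation $j$ belongs to round $i$, then $L_i\asymp d_i\asymp j+1$ and $\alpha_j\asymp2^i$. Hence $S$ is a skeleton.

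When $l$ generations remain in round $i$, the number of choices is $\binom{ld_i}{d_i}\ge l^{d_i}$. Moreover, $L(L-1)\cdots(L-q+1)\ge(L/e)^q$ for $q\le L$. Applying this to each round, complete or not, we can take
\[
\log\Omega_n\ge\sum_{j<n}(\alpha_{j+1}-\alpha_j)\big(\log(j+1)-C\big)\ge\alpha_n\log n-C'n^2.
\]
In the last step, we used $\sum_{j\le n}j\log(n/j)=O(n^2)$. Now apply Lemma \ref{lem:dress} with $x=1$. Its first term is $\alpha_n\log n+O(n^2)$ and its sum is $O(n^2)$. The terms $\alpha_n\log n$ cancel, so $\Qb$ is $s$-tame for some finite $s$.

Send a unit mass from the root along $S$, dividing it equally at each split. A vertex $v$ of round $i$, other than the root, receives mass at most $2^{-i}\le C|v|^{-2}$. Any set $\Pi$ of non-root vertices which meets all the rays of $S$ therefore satisfies $\sum_{v\in\Pi}|v|^{-2}\ge1/C$. This shows that $\Hs\ge1/C$, $\Qb$-a.s.
\end{proof}

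\section{Lower bound on the cost}\label{sec:lower}

It remains to prove Point 3 of Proposition \ref{prop:costs}. Large generations are unlikely by \eqref{eq:tail}. In small generations, ancestral lines tend to merge quickly, which makes it unlikely that many of them stay distinct. We add up these two costs at generations $n$ where $Z_n/n^3$ is close to its upper limit. The second cost is a large deviation for a discrete version of Kingman's coalescent; compare with \cite{DPS}.

\subsection{Ancestral lines}

Fix $n$. For $j\le n$, let $K_j$ be the number of vertices of generation $j$ which have a descendant in generation $n$. Then $k_j\le K_j\le Z_j$, the sequence $K_j$ is nondecreasing, and $K_n=Z_n$.

\begin{lemma}\label{lem:lines}
Under $\Pb$, condition on the sizes $Z_0,\dots,Z_n$, with $Z_n\ge1$, and let $j_0<n$. For any $\theta_j\ge0$, the conditional probability of a given sequence of values $K_{j_0},\dots,K_n$ is at most
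\begin{equation}\label{eq:lines}
\exp\sum_{j=j_0}^{n-1}\Big(\theta_j(K_{j+1}-K_j)-\mu_j(1-e^{-\theta_j})\Big),\qquad\text{where}\quad\mu_j:=\frac{K_{j+1}(K_{j+1}-1)}{Z_j+K_{j+1}-1}.
\end{equation}
\end{lemma}

\begin{proof}
Condition in addition on $K_{j+1},\dots,K_n$. By \eqref{eq:Pw}, the offspring numbers of generation $j$ form a uniform composition of $Z_{j+1}$ into $Z_j$ nonnegative parts. They are independent of the list of subtrees rooted in generation $j+1$. This list is exchangeable, because we have only conditioned on symmetric functions of it. The $K_{j+1}$ vertices with descendants in generation $n$ therefore form an independent uniform subset of generation $j+1$.

Counting these vertices parent by parent gives a composition of $K_{j+1}$ into $Z_j$ nonnegative parts. By the slot count \eqref{eq:slots}, each such composition arises in the same number of ways, so it is uniform. Its number of nonzero parts is $K_j$. Hence $K_{j+1}-K_j$ takes the value $i$ with probability
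\[
\binom{K_{j+1}-1}{i}\binom{Z_j}{K_{j+1}-i}\Big/\binom{Z_j+K_{j+1}-1}{K_{j+1}}.
\]
This is a hypergeometric law with mean $\mu_j$. Its exponential moments are at most those of the corresponding binomial law \cite[Theorem 4]{Hoe}, and hence at most those of the Poisson law with mean $\mu_j$. By Markov's inequality, the probability above is at most $\exp(\theta_ji-\mu_j(1-e^{-\theta_j}))$. We conclude by multiplying over $j$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:costs}, Point 3}

\begin{proof}
Suppose for contradiction that $s<\kappa_-$, that $\Qb$ is $s$-tame and that $\liminf k_j/j^2\ge1$, $\Qb$-a.s. Since $s<1$, \eqref{eq:tail} and \eqref{eq:BC} show that $X:=\limsup2Z_j/j^3\le1$, $\Qb$-a.s.

Fix a small $\eps>0$. For each multiple $x$ of $\eps$ in $(0,2]$, let $U_n(x)$ be the event that
\[
Z_n\ge(x-2\eps)n^3/2\qquad\text{and}\qquad(1-\eps)j^2\le K_j\le Z_j\le xj^3/2\quad\text{for all }j\in[\eps n,n].
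\]
It depends only on the first $n$ generations. If $x$ is the smallest multiple of $\eps$ which is strictly larger than $X$, then $U_n(x)$ occurs for infinitely many $n$. By \eqref{eq:BC}, we get a contradiction for small $\eps$ once we prove that, for each $x$ and with an absolute constant $C$,
\begin{equation}\label{eq:goal}
\limsup_{n\to\infty}n^{-2}\log\Pb(U_n(x))\le-\kappa_-+C\eps.
\end{equation}

Let $j_0=\lceil\eps n\rceil$ and $j_1=\lfloor(1-\eps)n\rfloor$. Fix generation sizes compatible with $U_n(x)$. There are at most $n^{3n}=e^{o(n^2)}$ compatible sequences $K_{j_0},\dots,K_n$. We bound the probability of each by Lemma \ref{lem:lines}, with a choice of $\theta_j$ which depends on the sequence.

Suppose first that $K_{j_1}>n^{11/4}$. Then $\mu_j\ge n^{5/2}/4$ for $j_1\le j<n$. With $\theta_j=1$, the exponent in \eqref{eq:lines} is at most $n^3-\eps n^{7/2}/8$. These sequences are negligible.

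Suppose now that $K_{j_1}\le n^{11/4}$. We take $\theta_j=\vartheta(K_{j+1}/n^2)$, where the nonincreasing function $\vartheta$ is defined by
\[
1-e^{-\vartheta(u)}=\frac49\min\Big(1,\frac{4}{25u^2}\Big),\qquad u>0.
\]
By monotonicity and an integration by parts, with $c=4/15$,
\[
\sum_j\theta_j(K_{j+1}-K_j)\le n^2\int_0^\infty\vartheta(u)\,\d u=n^2\int_{2/5}^\infty\frac{2c^2}{u^2-c^2}\,\d u=\frac{4\log5}{15}\,n^2.
\]
For $j_0\le j<j_1$, we have $Z_j+K_{j+1}\le(1+o(1))xj^3/2$ and $K_{j+1}\ge(1-\eps)j^2$. Therefore
\[
\mu_j(1-e^{-\theta_j})\ge\big((1-\eps)^2-o(1)\big)\,\frac49\,\min\Big(j^2,\frac25n^2\Big)^2\frac{2}{xj^3}.
\]
Summing over these $j$ and substituting $t=j^2/n^2$, we obtain
\[
\sum_j\mu_j(1-e^{-\theta_j})\ge(1-C\eps-o(1))\,\frac{4n^2}{9x}\int_0^1\frac{\min(t,2/5)^2}{t^2}\,\d t=(1-C\eps-o(1))\,\frac{64}{225x}\,n^2.
\]
Finally, \eqref{eq:tail} gives $\Pb(Z_n\ge(x-2\eps)n^3/2)\le e^{-(x-2\eps-o(1))n^2}$. Altogether, the left-hand side of \eqref{eq:goal} is at most
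\[
-x+2\eps-(1-C\eps)\frac{64}{225x}+\frac{4\log5}{15}\le-\frac{16}{15}+\frac{4\log5}{15}+C'\eps=-\kappa_-+C'\eps,
\]
by the inequality of arithmetic and geometric means. This proves \eqref{eq:goal}.
\end{proof}

\appendix

\section{Frostman's lemma on the space of trees}\label{app:frostman}

We prove Lemma \ref{lem:frostman} by the classical capacitability argument for Hausdorff contents; see e.g.\ \cite{Car}. We use Choquet's theorem \cite[Chapter III]{DM} in the following form. Let $\Lambda$ be a monotone set function on a compact metric space, which is continuous along increasing sequences of arbitrary sets and along decreasing sequences of compact sets. Then the value of $\Lambda$ on a Borel set is the supremum of its values on compact subsets.

\begin{proof}[Proof of Lemma \ref{lem:frostman}]
For a set $W$ of words, let $\lambda(W):=\sum_{w\in W}e^{s|w|^2}\Pb[w]$. For $F\subset\T_M$, let $\Lambda(F)\le1$ be the infimum of $\lambda(W)$ over the sets $W$ whose cylinders cover $F$. We must show that $\Lambda(E\cap\T_M)=0$.

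Cylinders are open, so $\Lambda$ is continuous along decreasing sequences of compact sets. Next, let $F_i\uparrow F$ and $\delta>0$. Choose covers $W_i$ of $F_i$ with $\lambda(W_i)\le\Lambda(F_i)+\delta2^{-i}$. Let $V_i$ be the set of words of $W_1\cup\dots\cup W_i$ which have no proper prefix in this union. Each point of $F_{i-1}$ is covered both by $V_{i-1}$ and by $W_i$, but only once by $V_i$. The words discarded in passing from the disjoint union of $V_{i-1}$ and $W_i$ to $V_i$ therefore cover $F_{i-1}$. This gives
\[
\lambda(V_i)\le\lambda(V_{i-1})+\lambda(W_i)-\Lambda(F_{i-1}),
\]
and by induction $\lambda(V_i)\le\Lambda(F_i)+\delta$. The words of $\bigcup_iW_i$ which have no proper prefix in this union cover $F$, and each of them belongs to $V_i$ for all large $i$. By Fatou's lemma, $\Lambda(F)\le\lim_i\Lambda(F_i)+\delta$. Choquet's theorem thus applies to $\Lambda$.

Suppose that $\Lambda(E\cap\T_M)>0$. Then $\Lambda(F)>0$ for some compact set $F\subset E\cap\T_M$. The words whose cylinders meet $F$ form a locally finite rooted tree. Give each word $w$ the capacity $e^{s|w|^2}\Pb[w]$. By the max-flow min-cut theorem \cite[Section 3.1]{LP}, there is a flow from the root to infinity which respects these capacities and whose strength is the infimum of the capacities of cutsets. This infimum is $\Lambda(F)>0$. Since $F$ is closed, the flow defines a measure on $F$. After normalisation, this is an $s$-tame law carried by $E$, which contradicts $s<\cost(E)$.
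\end{proof}

\end{document}
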